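\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dims}{dim_S}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On slices of Kleinian limit sets and Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\C$ be a fractal generated by non-linear conformal dynamics. We study when
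\[
\dim(K\cap\ell)\le\max\{0,\dim K-1\}
\]
holds for \emph{every} line $\ell$, and more generally for every $C^1$ curve. For the limit set of a convex cocompact Kleinian group we show that the only obstruction is a subgroup which preserves a circle and whose critical exponent exceeds the right-hand side. For the Julia set of a hyperbolic polynomial $x^2+c$ the inequality holds whenever $c$ is not real. In both settings we obtain an exact formula for the supremum of the dimensions of slices. No Diophantine or genericity assumptions are made.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{slice} of a compact set $K\subset\C$ is its intersection with a line. By Marstrand's slicing theorem, almost every line $\ell$ satisfies
\begin{equation}\label{eq-slice}
\dim(K\cap\ell)\le\max\{0,\dim K-1\},
\end{equation}
where $\dim$ is the Hausdorff dimension. A principle going back to Furstenberg \cite{Fu} predicts that for a dynamically defined set, \eqref{eq-slice} holds for every line unless the dynamics offers a visible reason for it to fail. This has been confirmed for several classes of sets generated by similarities. In this paper we confirm it for two classical families of non-linear fractals. Our bounds are uniform and apply to curves as well as to lines, and we express them through the following quantity.

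\begin{definition}
An \emph{arc} is the image of a $C^1$ embedding $[0,1]\to\C$. A family of arcs is \emph{compact} if it is parametrised by a set of embeddings which is compact in the $C^1$ topology. The \emph{slice dimension} $\dims K$ is the infimum of all $s\ge0$ with the following property: for every compact family $\cF$ there is a constant $C$ such that for all $\gamma\in\cF$ and $0<r<1$, the set $\{x\in K:\dist(x,\gamma)\le r\}$ can be covered by $Cr^{-s}$ discs of radius $r$.
\end{definition}

Thus every line, circle and arc meets $K$ in a set of upper box dimension at most $\dims K$. The sets considered below are Ahlfors regular \cite{Su79,Su83}, so the other half of Marstrand's theorem \cite[Chapter 10]{Ma} gives
\begin{equation}\label{eq-lower}
\dims K\ge\sup_\ell\dim(K\cap\ell)\ge\max\{0,\dim K-1\}.
\end{equation}

Let $\Gamma<\mathrm{PSL}_2(\C)$ be a discrete group with limit set $\Lambda$ and critical exponent $\delta(\Gamma)$. It is \emph{convex cocompact} if it acts cocompactly on the convex hull of $\Lambda$ in hyperbolic space, and then $\dim\Lambda=\delta(\Gamma)$ \cite{Su79}. Unless $\Lambda$ is the whole sphere, we may conjugate $\Gamma$ so that $\Lambda\subset\C$. We count lines among circles, and write $\Gamma_C$ for the stabiliser in $\Gamma$ of a circle $C$.

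\begin{theorem}\label{thm-klein}
Let $\Gamma$ be a non-elementary convex cocompact group with limit set $\Lambda\subset\C$. Then
\[
\dims\Lambda=\sup_C\dim(\Lambda\cap C)=\max\Big\{0,\ \delta(\Gamma)-1,\ \sup_C\delta(\Gamma_C)\Big\},
\]
where the suprema are taken over all circles.
\end{theorem}

Elementary subgroups of $\Gamma$ contain no parabolic elements and so have critical exponent zero. This gives the following.

\begin{corollary}\label{cor-klein}
Suppose in addition that no non-elementary subgroup of $\Gamma$ preserves a circle. Then for every line, circle or arc $\gamma$,
\[
\overline{\dim}_{\rm B}(\Lambda\cap\gamma)\le\max\{0,\dim\Lambda-1\}.
\]
\end{corollary}

The hypothesis holds, for instance, if no loxodromic element of $\Gamma$ has real trace. In Schottky space and in quasi-Fuchsian space this excludes only a countable union of proper real-analytic subsets.

\subsection{Julia sets and self-conformal sets}

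Let $J_c$ be the Julia set of $x\mapsto x^2+c$. The polynomial is \emph{hyperbolic} if some iterate is expanding on $J_c$.

\begin{theorem}\label{thm-julia}
Suppose that $x^2+c$ is hyperbolic and $c\ne0$.
\begin{enumerate}
\item If $c\notin\R$, then $\dims J_c=\max\{0,\dim J_c-1\}$. In particular, \eqref{eq-slice} holds for every line.
\item If $c\in\R$, then $\dims J_c=\max\{0,\dim J_c-1,\dim(J_c\cap\R)\}$.
\end{enumerate}
\end{theorem}

For general self-conformal sets we obtain a sufficient condition. Let $\Phi=\{f_a\}_{a\in\cA}$ be a finite family of injective holomorphic maps of the unit disc $\D$ onto relatively compact subsets of $\D$. Its attractor is the non-empty compact set $K=\bigcup_af_a(K)$. A left-infinite word $p=\ldots a_{-1}a_0$ is called a \emph{past}. After an affine normalisation the maps $f_{a_{-n}}\circ\dots\circ f_{a_0}$ converge to a univalent map $\varphi_p$, the \emph{limit geometry} of $p$; see Section \ref{sec-prelim}. An arc is \emph{straight for $p$} if $\varphi_p$ maps it into a line.

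\begin{theorem}\label{thm-ifs}
Suppose that the sets $f_a(K)$ are disjoint, and that no arc passing through a point of $K$ is straight for two different pasts. Then $\dims K=\max\{0,\dim K-1\}$.
\end{theorem}

By Ahlfors regularity, these results have an immediate consequence for projections.

\begin{corollary}\label{cor-proj}
Let $K$ be a set as in Corollary \ref{cor-klein}, Theorem \ref{thm-julia}\,(1) or Theorem \ref{thm-ifs}, and let $\mu$ be the $(\dim K)$-dimensional Hausdorff measure on $K$. For every $\varepsilon>0$ there is a constant $C$ such that for every orthogonal projection $\pi:\C\to\R$ and every interval $I$ with $|I|\le1$,
\[
\mu(\pi^{-1}I)\le C|I|^{\min\{1,\dim K\}-\varepsilon}.
\]
\end{corollary}

We do not treat groups with cusps or general rational maps. When a subgroup $\Gamma_C$ produces large slices, we also do not determine which other circles give large slices.

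\subsection{History}

Furstenberg \cite{Fu} conjectured \eqref{eq-slice} for products of a $\times2$-invariant and a $\times3$-invariant set and lines not parallel to the axes. This was proved independently by Shmerkin \cite{Sh} and Wu \cite{Wu}, and later by Austin \cite{Au}. Shmerkin and Wu also treated separated planar self-similar sets whose maps share one contraction ratio and one irrational rotation. In these works the direction of a line evolves under magnification by an irrational rotation, and the unique ergodicity of this rotation is essential. Recently Shmerkin and Usuki \cite{SU} allowed the similarities to have different ratios and rotations, subject to a Diophantine condition. Their general framework includes self-conformal measures, but their slicing theorems concern self-similar sets.

For non-linear sets in the plane, much more is known about projections than about slices. Bruce and Jin \cite{BJ} and Py\"or\"al\"a \cite{Py} gave conditions under which every projection of a self-conformal measure has the expected dimension, and Algom, Rodriguez Hertz and Wang \cite{ARW} proved absolute continuity of these projections above dimension one. Such results ignore sets of measure zero and give no bound on an individual slice. For the sets it covers, Corollary \ref{cor-proj} upgrades the dimension statement to the optimal Frostman exponent. The earlier bounds for all slices that we know of have the form $\dim K-\eta$ with a small unspecified $\eta>0$. For Kleinian groups they follow from the decay estimates of Stratmann and Urba\'nski \cite{StU}.

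Theorem \ref{thm-klein} can also be compared with the theorem of McMullen, Mohammadi and Oh \cite{MMO} on closures of geodesic planes in rigid acylindrical manifolds. That classification fails for some quasi-Fuchsian groups, whereas Theorem \ref{thm-klein} needs no topological hypothesis. For Julia sets, Eremenko and van Strien \cite{ES} settled the extreme case where an open piece of the set lies in a smooth curve.

\subsection{Proof strategy}

Our starting point is the main idea of Py\"or\"al\"a \cite{Py}. For a non-linear conformal map $f$, the ratios $Df(x)Df(y)^{-1}$ generate all rotations when $x$ and $y$ range over a set which does not lie in a hypersurface. The small-scale statistics of a self-conformal measure are therefore isotropic, and Marstrand's theorem applies in any prescribed direction. The argument of \cite{Py} uses the relation $f\mu\ll\mu$. A slice, however, produces an arbitrary ergodic measure, for which no such relation is available.

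{\bf Step 1.} Following Furstenberg \cite{Fu}, we magnify a large slice to obtain an ergodic measure together with an equivariant line carrying much entropy (Proposition \ref{prop-reduction}).

{\bf Step 2.} We prove an entropy form of isotropy for arbitrary ergodic measures (Proposition \ref{prop-isotropy}): unless the measure is \emph{flat}, the direction of the line has full entropy. Resampling the past turns the line by the argument of a ratio $\varphi_{p'}'/\varphi_p'$. We resample the past and the future alternately many times. Adjacent blocks of length $n$ in any stationary process share only $o(n)$ bits of information, so at most scales these turns are nearly independent, and the central limit theorem spreads out their sum. Marstrand's argument then bounds the entropy of the line. The use of the Berry--Esseen theorem one scale at a time is taken from Hochman \cite{Ho}. A related comparison of magnified measures through entropy appears in \cite{BKPW}.

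{\bf Step 3.} We identify the flat measures. For Kleinian groups we show that they come from stabilisers of circles, by following the divergence of two nearby circles, in the spirit of the shearing arguments of Ratner \cite{Ra}. For quadratic polynomials we continue a Schwarz reflection to the whole plane.

\section{Preliminaries}\label{sec-prelim}

Logarithms are to base $2$. We write $H$ for Shannon entropy and $I$ for mutual information.

\subsection{Limit geometries}

A \emph{system} consists of a finite alphabet $\cA$, a closed disc $B\subset\D$ centred at $0$, injective holomorphic maps $f_a:\D\to B$ with $|f_a'|\le1/2$ on $B$, and a set $\cL$ of finite words which is closed under taking subwords. An infinite word is \emph{admissible} if all its finite subwords lie in $\cL$. For a word $w=w_1\ldots w_n$ put
\[
f_w=f_{w_1}\circ\dots\circ f_{w_n},\qquad x_w=f_w(0),\qquad r_w=\max_B|f_w'|,\qquad \varphi_w=\frac{f_w-x_w}{f_w'(0)}.
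\]
Adding a letter at either end of $w$ multiplies $r_w$ by a factor which is bounded below and at most $1/2$. By Koebe's distortion theorem, $r_w\asymp|f_w'(0)|$, and on compact subsets of $\D$ the maps $\varphi_w$ are uniformly bi-Lipschitz and have uniformly bounded derivatives of each order. The identity $\varphi_{uw}'=\varphi_w'\cdot(f_u'\circ f_w)/f_u'(x_w)$ shows that $\varphi_{uw}-\varphi_w=O(r_w)$. Hence every past $p$ has a limit geometry $\varphi_p$, depending continuously on $p$, and
\begin{equation}\label{eq-limit}
\varphi_p-\varphi_w=O(r_w)\qquad\text{when $w$ is a suffix of $p$},
\end{equation}
on compact subsets of $\D$ and together with derivatives. This construction is due to Sullivan; see \cite{MY}. For every letter $a$,
\begin{equation}\label{eq-affine}
\varphi_p\circ f_a=A_{p,a}\circ\varphi_{pa},\qquad A_{p,a}(y)=\varphi_p(x_a)+(\varphi_p\circ f_a)'(0)\,y.
\end{equation}

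Let $\cL(r)=\{w\in\cL:r/2<r_w\le r\}$. We say that the system is \emph{regular with exponent $\delta$} if, as $r\to0$,
\begin{itemize}
\item[(H1)] $\sup_x\#\{w\in\cL(r):|x_w-x|\le r\}\le r^{-o(1)}$;
\item[(H2)] $\#\cL(r)\le r^{-\delta-o(1)}$;
\item[(H3)] the map $p\mapsto\varphi_p$ is finite-to-one on admissible pasts.
\end{itemize}
Condition (H3) is our non-linearity assumption. In Sections \ref{sec-ergodic}, \ref{sec-flat} and \ref{sec-directions} we fix a regular system.

\subsection{Ergodic measures}\label{sec-ergodic}

Let $\sigma$ be the left shift on $\cA^\Z$. For $\omega\in\cA^\Z$ write
\[
p=(\omega_t)_{t\le0},\quad q=(\omega_t)_{t\ge1},\quad P_n=\omega_{1-n}\ldots\omega_0,\quad Q_n=\omega_1\ldots\omega_n,\quad z=\lim_{n\to\infty}x_{Q_n}.
\]
Let $m$ be an ergodic invariant probability measure on admissible sequences, with entropy $h>0$. Put
\[
\chi=-\int\log|f_{\omega_1}'(z\circ\sigma)|\,dm\ge1,\qquad \dim m=h/\chi.
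\]
We have $H(Q_n\mid p)=H(P_n\mid q)=nh$ and $H(Q_n)=nh+o(n)$, and therefore
\begin{equation}\label{eq-mutual}
I(Q_n;p)=o(n),\qquad I(P_n;q)=o(n).
\end{equation}
We use such bounds through the elementary inequality
\begin{equation}\label{eq-KL}
\alpha(E)\log\frac1{\beta(E)}\le D(\alpha\|\beta)+1,
\end{equation}
where $\alpha,\beta$ are probability measures, $E$ is an event and $D$ is relative entropy.

Write $m(u)$ for the measure of the cylinder $\{Q_{|u|}=u\}$. A word $w\in\cL$ of length $n$ is \emph{$\varepsilon$-typical} if every prefix $u$ of $w$ satisfies
\[
\big|\log m(u)+h|u|\big|\le\varepsilon n,\qquad \big|\log r_u+\chi|u|\big|\le\varepsilon n.
\]
By the Shannon--McMillan--Breiman and ergodic theorems, almost surely $Q_n$ is $\varepsilon$-typical for all large $n$.

\begin{lemma}\label{lemma-count}
Let $d=\dim m$.
\begin{enumerate}
\item For large $n$, a disc of radius $\rho\ge2^{-\chi n}$ contains $x_w$ for at most $\rho^d2^{(h+O(\varepsilon))n}$ of the $\varepsilon$-typical words $w$ of length $n$.
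\item We have $d\le\delta$, and a Borel set containing $z$ with positive probability has dimension at least $d$.
\item Let $V_n$ be random variables, defined jointly with $\omega$, such that $I(Q_n;V_n)=o(n)$, and let $\zeta_n\in\C$ be a function of $V_n$. Then $\PP(|z-\zeta_n|\le2^{-cn})\to0$ for every $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume $\rho\le1$. Let $t=\lfloor\chi^{-1}\log(1/\rho)\rfloor$. If $w$ is counted and $u$ is its prefix of length $t$, then $r_u=\rho2^{O(\varepsilon n)}$ and $x_u$ is within $\rho2^{O(\varepsilon n)}$ of the centre of the disc. By (H1) there are $2^{O(\varepsilon n)}$ such prefixes. Comparing measures of cylinders, each has at most $2^{h(n-t)+2\varepsilon n}$ typical extensions.

For large $n$ there are at least $2^{(h-2\varepsilon)n}$ typical words of length $n$, and they have $r_w\ge2^{-(\chi+\varepsilon)n}$. Thus (H2) gives $d\le\delta$. If we restrict $m$ to the event that $Q_n$ is typical for all $n\ge n_0$, then by (1) the law of $z$ gives mass at most $\rho^{d-O(\varepsilon)}$ to small discs of radius $\rho$. The mass distribution principle completes (2).

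For (3) we may assume $c<1$. Consider the event that $Q_n$ is $\varepsilon$-typical and $|x_{Q_n}-\zeta_n|\le2^{1-cn}$. If $Q_n$ and $V_n$ were independent, its probability would be at most $2^{-(cd-O(\varepsilon))n}$ by (1). For small $\varepsilon$, \eqref{eq-KL} shows that its actual probability tends to zero. Since $z-x_{Q_n}=O(2^{-n})$, the claim follows.
\end{proof}

Let $U$ be a function of $\omega$. Two random sequences $\omega,\omega'$ are \emph{coupled over $U$} if both have law $m$, they have the same value of $U$, and they are conditionally independent given $U$. In that case, for any function $V$ of $\omega$,
\begin{equation}\label{eq-coupled}
I\big(U;(V(\omega),V(\omega'))\big)\le2I(U;V).
\end{equation}
The conditional law of $p$ given $q$ has no atoms, since $-\frac1n\log m(P_n\mid q)\to h$ by the ergodic theorem. Together with (H3) this gives
\begin{equation}\label{eq-distinct}
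\varphi_p\ne\varphi_{p'}\quad\text{almost surely, if $\omega,\omega'$ are coupled over $q$}.
\end{equation}
The next lemma shows that the two geometries already differ to second order at $z$. Write $N_p=\varphi_p''/\varphi_p'$ and $N_w=\varphi_w''/\varphi_w'$.

\begin{lemma}\label{lemma-gradient}
If $\omega,\omega'$ are coupled over $q$, then $N_p(z)\ne N_{p'}(z)$ almost surely.
\end{lemma}

\begin{proof}
The function $G=N_p-N_{p'}$ is not identically zero, by \eqref{eq-distinct} and the normalisation of limit geometries at $0$. Let $V_n=(P_n,P_n')$. Conditional independence and \eqref{eq-mutual} give
\[
I(Q_n;V_n)\le I(Q_n;P_n)+I(P_n';(q,P_n))=I(Q_n;P_n)+I(P_n';q)=o(n).
\]
The function $G_n=N_{P_n}-N_{P_n'}$ is determined by $V_n$, and $G_n-G=O(2^{-n})$ by \eqref{eq-limit}. Fix a closed disc $B'\subset\D$ containing $B$ in its interior. If $G(z)=0$, then by Rouch\'e's theorem there is an integer $k$ such that for all large $n$, the function $G_n$ has at most $k$ zeros in $B'$ and one of them is within $2^{-n/k}$ of $z$. For each fixed $k$ the probability of this event tends to zero with $n$, by Lemma \ref{lemma-count}\,(3).
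\end{proof}

\subsection{Flat measures}\label{sec-flat}

Let $\mu_p$ be the conditional law of $z$ given $p$, and let $\nu_p=\varphi_p\mu_p$ be its image in the limit geometry.

\begin{definition}
An ergodic measure $m$ of positive entropy is \emph{flat} if $\nu_p$ is almost surely supported on a line.
\end{definition}

By \eqref{eq-affine}, almost surely $A_{p,\omega_1}\nu_{p\omega_1}\ll\nu_p$. So by ergodicity, if $m$ is not flat then almost surely $\nu_p$ is not supported on any line. If $m$ is flat, the supporting line $L(p)$ is unique, because Lemma \ref{lemma-count}\,(3) with $V_n=p$ shows that $\nu_p$ is not a point mass. It follows that
\begin{equation}\label{eq-equivariant}
L(p)=A_{p,\omega_1}L(p\omega_1).
\end{equation}
The analytic curve $C(p)=\varphi_p^{-1}L(p)$ passes through $z$. Although it is defined by the past, its germ at $z$ is also determined by the future.

\begin{lemma}\label{lemma-flat}
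If $m$ is flat and $\omega,\omega'$ are coupled over $q$, then almost surely $C(p)$ and $C(p')$ coincide near $z$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the law of the configuration $(z,p,L(p),p',L(p'))$. Let $\lambda_n$ be its law when $\omega,\omega'$ are instead coupled over $Q_n$, with $z=z(\omega)$. Martingale convergence shows that $\lambda_n\to\lambda$ weakly.

Given a configuration $(z,p,L,p',L')$, parametrise $L$ by arc length as $t\mapsto y(t)$, define $t_z$ by $y(t_z)=\varphi_p(z)$, and let $g(t)$ be the signed distance from $\varphi_{p'}\varphi_p^{-1}(y(t))$ to $L'$. The function $g$ extends holomorphically to a complex neighbourhood of $t_z$. Locally we can make these choices so that $g$ depends only on $(p,L,p',L')$, and does so continuously.

Suppose that $g\not\equiv0$ for some configuration in the support of $\lambda$, and let $k\ge1$ be its order of vanishing at $t_z$. By Rouch\'e's theorem this configuration has an open neighbourhood $\mathcal U$ on which
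\[
|g(t_z)|\gtrsim\prod_{i=1}^k|t_z-t_i|,
\]
where the zeros $t_i$ depend only on $(p,L,p',L')$. Under the coupling over $Q_n$ we have $z(\omega')\in C(p')$ and $z-z(\omega')=O(2^{-n})$, so $g(t_z)=O(2^{-n})$. Hence on $\mathcal U$ the point $z$ is within $O(2^{-n/k})$ of one of $k$ points determined by $(p,p')$. By \eqref{eq-mutual} and \eqref{eq-coupled}, $I(Q_n;(p,p'))=o(n)$, so Lemma \ref{lemma-count}\,(3) gives $\lambda_n(\mathcal U)\to0$. This contradicts $\liminf_n\lambda_n(\mathcal U)\ge\lambda(\mathcal U)>0$.
\end{proof}

\subsection{Coding limit sets and Julia sets}\label{sec-coding}

Let $K$ be the limit set of Theorem \ref{thm-klein} or the Julia set of Theorem \ref{thm-julia}. A \emph{branch} means an element of $\Gamma$ in the first case, and an inverse branch of an iterate of the polynomial in the second. Both actions are expanding on $K$. So there is $\rho>0$ such that every $x\in K$ equals $g(y)$, where $y\in K$ and $g$ is a branch which is univalent with $|g'|\le1/10$ on the disc $B(y,5\rho)$. Here $g$ can be taken from a finite subset of $\Gamma$, or from the inverse branches of one fixed iterate.

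Choose a $\rho$-dense set $\{b_1,\dots,b_M\}\subset K$, and put $\iota_i(x)=b_i+4\rho x$ and $B=\{|x|\le1/2\}$. For $x,y,g$ as above with $|x-b_i|\le\rho$ and $|y-b_j|\le\rho$, we introduce the letter $a=(i,j,g)$ and the map $f_a=\iota_i^{-1}\circ g\circ\iota_j:\D\to B$. This is a finite alphabet. We call $i$ and $j$ the initial and final indices of $a$. A \emph{path} is a word in which the final index of each letter is the initial index of the next. Two paths are equivalent if they have the same initial index, the same final index and the same map $f_w$. Order paths first by length and then lexicographically, and let $\cL$ consist of the first path in each class. Then $\cL$ is closed under taking subwords. By construction,
\begin{equation}\label{eq-cover}
\text{for small $r$, each $x\in K$ lies in some $\iota_if_w(B)$ with $w\in\cL$ and $r\lesssim r_w\le r$}.
\end{equation}

\begin{lemma}\label{lemma-coding}
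This system satisfies {\rm(H1)}, and {\rm(H2)} with $\delta=\dim K$.
\end{lemma}

\begin{proof}
Consider words $w\in\cL(r)$ with $|x_w-x|\le r$ and with given initial and final indices. In the Kleinian case the maps $(f_w-x)/r$ lie in a fixed compact subset of $\mathrm{PSL}_2(\C)$. Hence so do the quotients $f_w^{-1}\circ f_{w'}$, and discreteness bounds the number of words. In the polynomial case there are $O(\log(1/r))$ possible lengths. Distinct words of the same length give distinct inverse branches of one iterate, so the sets $f_w(\D)$ are disjoint, and each contains a disc of radius $\asymp r$ about $x_w$. This proves (H1). Since $\iota_i(x_w)\in K$ for the initial index $i$ of $w$, (H2) follows from (H1) and the Ahlfors regularity of $K$.
\end{proof}

\section{On the directions of equivariant lines}\label{sec-directions}

Let $X$ be the compact space of pairs $(\omega,\ell)$, where $\omega$ is admissible and $\ell$ is a line through $\varphi_p(z)$. By \eqref{eq-affine}, the formula
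\[
T(\omega,\ell)=(\sigma\omega,A_{p,\omega_1}^{-1}\ell)
\]
defines a homeomorphism of $X$. In this section $(\omega,\ell)$ is distributed according to a $T$-invariant probability measure whose first marginal $m$ is ergodic with $h>0$. Let $\theta\in\R/\Z$ be the angle of $\ell$ divided by $\pi$, and let $\theta|_n$ be its truncation to $n$ binary digits.

\begin{proposition}\label{prop-isotropy}
If $m$ is not flat, then $H(\theta|_n\mid P_n,Q_n)=n-o(n)$.
\end{proposition}

The proof uses two lemmas. The first is an elementary case of Ledrappier's invariance principle \cite{Le}. Let
\begin{equation}\label{eq-theta}
\vartheta=\theta-\tfrac1\pi\arg\varphi_p'(z)
\end{equation}
be the direction at $z$ of the curve $\varphi_p^{-1}\ell$.

\begin{lemma}\label{lemma-invariance}
The variables $\theta$ and $q$ are conditionally independent given $p$. The variables $\vartheta$ and $p$ are conditionally independent given $q$.
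\end{lemma}

\begin{proof}
The difference $\theta\circ T^n-\theta$ is a function of $(p,Q_n)=p\circ T^n$. For $k\in\Z$, it follows from invariance that the $L^2$ norm of the martingale $\E(e^{2\pi ik\theta}\mid p,Q_n)$ does not depend on $n$. The martingale is therefore constant, so the conditional law of $\theta$ given $\omega$ equals its conditional law given $p$. Differentiating \eqref{eq-affine} gives $\vartheta\circ T-\vartheta=-\frac1\pi\arg f_{\omega_1}'(z\circ\sigma)$, which is a function of $q$. The same argument applied to $T^{-1}$ proves the second claim.
\end{proof}

Let $W_j$ be the shortest prefix $w$ of $q$ with $r_w\le2^{-j}$. Then $|W_j|\le j$ and $r_{W_j}\asymp2^{-j}$, and a given prefix equals $W_j$ for boundedly many $j$. For a probability measure $\nu$ on $\C$, let $v(\nu)$ be the least variance of an orthogonal projection of $\nu$ to a line. Let $v_j$ be the value of $v$ at the conditional law of $z$ given $W_j$.

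\begin{lemma}\label{lemma-variance}
If $m$ is not flat, then for every $\varepsilon>0$ there is $c>0$ such that
\[
\frac1n\sum_{j=1}^n\PP(v_j<c4^{-j})\le\varepsilon\qquad\text{for all large $n$}.
\]
\end{lemma}

\begin{proof}
Given $p$ and $W_j=w$, the law of $z$ is $f_w\mu_{pw}$. This is the image of $\varphi_w\mu_{pw}$ under a similarity of ratio $\asymp2^{-j}$. Since $v$ is concave, \eqref{eq-limit} gives
\[
4^jv_j\ge c_1\E\big(v(\nu_{pW_j})\mid W_j\big)-O(2^{-j})
\]
for some $c_1>0$. By stationarity, for every $\eta>0$,
\[
\frac1n\sum_{j=1}^n\PP\big(v(\nu_{pW_j})<\eta\big)\lesssim\frac1n\sum_{t=1}^n\PP\big(v(\nu_{pQ_t})<\eta\big)=\PP\big(v(\nu_p)<\eta\big).
\]
The right-hand side tends to zero with $\eta$, because $v(\nu_p)>0$ almost surely. The lemma follows by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-isotropy}]
Put $Y=(p,\theta)$ and $Z=(q,\vartheta)$. Lemma \ref{lemma-invariance} gives
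\begin{equation}\label{eq-YZ}
H(Q_n\mid Y)=H(P_n\mid Z)=nh.
\end{equation}
In particular $I(\theta|_n;Q_n\mid P_n)\le I(Y;Q_n)=o(n)$, so it is enough to prove that $H(\theta|_n\mid P_n)\ge n-o(n)$. Fix $\varepsilon>0$. We will choose, in this order, a small $c>0$ and large integers $a,k,l$, and then let $n\to\infty$.

\emph{Resampling.} Let $Y^0,Z^1,Y^1,\dots,Z^k,Y^k$ be the Markov chain in which each of the pairs $(Y^{i-1},Z^i)$ and $(Y^i,Z^i)$ has the law of $(Y,Z)$. We use the same superscripts for functions of these variables. By \eqref{eq-theta}, $\theta^k$ is the class modulo one of the real number
\[
\Theta=\theta^0+\sum_{i=1}^ku_i(z^i),\qquad u_i=\frac1\pi\arg\frac{\varphi_{p^i}'}{\varphi_{p^{i-1}}'},
\]
where we take $\theta^0\in[0,1)$ and $u_i(0)=0$. Note that $|\nabla u_i|=\frac1\pi|N_{p^i}-N_{p^{i-1}}|$. By Lemma \ref{lemma-invariance} the sequences $(p^{i-1},q^i)$ and $(p^i,q^i)$ are coupled over $q$. So by Lemma \ref{lemma-gradient}, $\nabla u_i(z^i)$ is almost surely non-zero, and its law does not depend on $i$ or $k$.

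\emph{Approximate independence.} Let $R=(\theta^0|_n,P_n^0,\dots,P_n^k)$. Revealing the blocks in the order of the chain and using \eqref{eq-YZ} and the Markov property, we get
\[
H(R,Q_n^1,\dots,Q_n^k)\ge H(\theta^0|_n,P_n^0)+2knh.
\]
Since $H(R)\le H(\theta^0|_n,P_n^0)+knh+o(n)$, it follows that
\begin{equation}\label{eq-total}
\sum_iH(Q_n^i)-H(Q_n^1,\dots,Q_n^k\mid R)=o(n).
\end{equation}
For $j\le n$ let $\cG_j$ be the $\sigma$-algebra generated by $R,W_j^1,\dots,W_j^k$, and put
\[
D_j=\sum_iH(W_j^i)-H(W_j^1,\dots,W_j^k\mid R)\ge0.
\]
Let $\alpha_j$ be the conditional law of $(W_{j+l}^1,\dots,W_{j+l}^k)$ given $\cG_j$. Let $\beta_j$ be the product over $i$ of the conditional laws of $W_{j+l}^i$ given $W_j^i$. The chain rule gives
\[
D_{j+l}-D_j=\E\,D(\alpha_j\|\beta_j).
\]
The same identity with $Q_n^i$ in place of $W_{j+l}^i$ shows that each $D_j$ is at most the quantity in \eqref{eq-total}. Summing over $j$ and using Pinsker's inequality, we obtain
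\begin{equation}\label{eq-TV}
\frac1n\sum_{j\le n-l}\E\|\alpha_j-\beta_j\|_{\rm TV}\to0.
\end{equation}

\emph{Linearisation.} Define $\tilde u_i$ like $u_i$, with $P_n^{i-1},P_n^i$ in place of $p^{i-1},p^i$. The vector $e_i=\nabla\tilde u_i(x_{W_j^i})$ is $\cG_j$-measurable and differs from $\nabla u_i(z^i)$ by $O(2^{-j})$. For $l\le j\le n-l$, Taylor's formula and \eqref{eq-limit} give
\begin{equation}\label{eq-taylor}
2^j\Theta=F_j+\sum_{i=1}^kX_i+O(k2^{-l}),\qquad X_i=2^j\big\langle e_i,x_{W_{j+l}^i}-x_{W_j^i}\big\rangle,
\end{equation}
where $F_j$ is $\cG_j$-measurable and $X_i=O(1)$.

Call $i$ \emph{good} if $|e_i|\ge c$ and $v_j^i\ge c4^{-j}$; this is a $\cG_j$-measurable condition. Choose $j$ uniformly from $\{l,\dots,n-l\}$, independently of the chain. By Lemma \ref{lemma-variance} we can fix $c$, depending on $\varepsilon$ but not on $k$ or $l$, so that for large $n$ each $i$ is good with probability at least $1-\varepsilon$. By Markov's inequality and \eqref{eq-TV}, for large $n$ the following event has probability at least $1-3\varepsilon$:
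\begin{equation}\label{eq-event}
\text{at least $k/2$ indices are good, and }\|\alpha_j-\beta_j\|_{\rm TV}\le1/k.
\end{equation}

\emph{The central limit theorem.} Fix $j$ and an atom of $\cG_j$ for which \eqref{eq-event} holds. Under $\beta_j$ the $X_i$ are independent. If $l$ is large, then the error in \eqref{eq-taylor} is at most $1$, and $X_i$ has variance at least $c^3/2$ for good $i$. So the variance $s^2$ of $\sum_iX_i$ under $\beta_j$ satisfies $c^3k/4\le s^2\lesssim k$. By the Berry--Esseen theorem, \eqref{eq-taylor} and \eqref{eq-event}, there is a Gaussian measure $\mathcal N$ of variance $s^2$ such that
\[
\PP(2^j\Theta\in E\mid\cG_j)=\mathcal N(E)+O(1/s)\qquad\text{for every interval $E$},
\]
with an implicit constant depending only on the system.

Consider the dyadic intervals of length $2^{a+1}$ within distance $s/\varepsilon$ of the mean of $\mathcal N$. For large $s$ their union has conditional probability at least $1-\varepsilon$. Each half of such an interval has $\mathcal N$-measure $\gtrsim_\varepsilon2^a/s$, and the ratio of the $\mathcal N$-measures of the two halves tends to $1$ uniformly as $s\to\infty$. Taking first $a$ and then $k$ large, we conclude that on this atom
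\[
H\big(\lfloor2^{j-a}\Theta\rfloor\bigm|\lfloor2^{j-a-1}\Theta\rfloor\big)\ge1-2\varepsilon.
\]
The binary digits of $\Theta$ after the point are those of $\theta^k$, and $P_n^k$ is $\cG_j$-measurable. As conditioning does not increase entropy, summing over the digits gives $H(\theta^k|_n\mid P_n^k)\ge(1-6\varepsilon)n$ for large $n$.
\end{proof}

We can now run the usual averaging proof of Marstrand's theorem.

\begin{proposition}\label{prop-marstrand}
If $m$ is not flat, then $H(\omega_1\mid p,\ell)\le\max\{0,h-\chi\}$.
\end{proposition}

\begin{proof}
Fix a small $\varepsilon>0$, and put $n'=\lceil\chi n\rceil$ and $\rho=2^{-(\chi-2\varepsilon)n}$. Let $\mathcal S(p,\ell)$ be the set of $\varepsilon$-typical words $w$ of length $n$ with $\dist(\varphi_p(x_w),\ell)\le\rho$. Since $\varphi_p(z)\in\ell$, we have $Q_n\in\mathcal S(p,\ell)$ with probability tending to one.

Write $x=x_{Q_{n'}}$ and $\varphi=\varphi_{P_{n'}}$. For each of the $2^{n'}$ possible values $\tau$ of $\theta|_{n'}$, let $S(\tau)$ be the number of typical $w$ for which $\varphi(x_w)$ is within $2\rho$ of the line through $\varphi(x)$ with direction $\tau$. The function $S$ is determined by $(P_{n'},Q_{n'})$, and $\#\mathcal S(p,\ell)\le S(\theta|_{n'})$ for large $n$. A given word $w$ is counted for a proportion $O(\min\{1,\rho/|x_w-x|\})$ of the directions. Summing over dyadic annuli around $x$ with Lemma \ref{lemma-count}\,(1), the average of $S$ is at most
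\[
\max\{\rho,\rho^{h/\chi}\}\,2^{(h+O(\varepsilon))n}=2^{(\max\{0,h-\chi\}+O(\varepsilon))n}.
\]
The proportion of directions at which $S$ exceeds $2^{\varepsilon n}$ times this bound is at most $2^{-\varepsilon n}$. By Proposition \ref{prop-isotropy} and \eqref{eq-KL}, the probability that $\theta|_{n'}$ is such a direction tends to zero. Hence
\[
H(Q_n\mid p,\ell)\le(\max\{0,h-\chi\}+O(\varepsilon))n+o(n).
\]
Finally, $(p,\ell,Q_t)$ and $(p,\ell)\circ T^t$ determine each other, so $H(Q_n\mid p,\ell)=nH(\omega_1\mid p,\ell)$.
\end{proof}

\section{Proofs of the main results}

All three theorems rest on the following proposition.

\begin{proposition}\label{prop-reduction}
Consider a regular system with exponent $\delta$, a compact family of arcs $\cF$ and a number $b\ge1$. Let
\[
s=\limsup_{r\to0}\ \sup_{\gamma\in\cF}\frac{\log\#\{w\in\cL:r/b\le r_w\le r,\ \dist(x_w,\gamma)\le br\}}{\log(1/r)}.
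\]
If $s>\max\{0,\delta-1\}$, then there is a flat measure $m$ with $\dim m\ge s$.
\end{proposition}

\begin{proof}
The words counted at scale $r$ have length $\asymp\log(1/r)$. So we can find $r_k\to0$, arcs $\gamma_k\in\cF$ and sets $\mathcal W_k$ of counted words of a common length $n_k$ such that, for some $\chi_0>0$,
\[
\frac{\log(1/r_k)}{n_k}\to\chi_0,\qquad\frac{\log\#\mathcal W_k}{n_k}\to s\chi_0.
\]
If $u$ is a prefix of a word in $\mathcal W_k$, then $\dist(x_u,\gamma_k)=O(r_u)$. Take the tangent line to $\gamma_k$ at a point nearest to $x_u$, and let $\ell_u$ be its image under $y\mapsto(y-x_u)/f_u'(0)$. All these lines meet a fixed disc. Choose $w\in\mathcal W_k$ and $t\in\{0,\dots,n_k-1\}$ uniformly and independently, extend $w$ in both directions by a fixed letter, and let $\PP_k$ be the law of $(\sigma^tw,\ell_{w_1\ldots w_t})$. After passing to a subsequence, $\PP_k$ converges weakly to a probability measure $\PP$.

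Since $\cF$ is compact, its arcs are uniformly close to their tangent lines at small scales. Hence, if $w=uv$ and $a$ is the first letter of $v$, then as $|u|,|v|\to\infty$ the distance from $\varphi_u(x_v)$ to $\ell_u$ tends to zero. So does the distance, in the space of lines, between $A_{p,a}^{-1}\ell_u$ and $\ell_{ua}$ for any past $p$ ending in $u$. Both limits are uniform, so $\PP$ is a $T$-invariant measure on $X$. By the chain rule,
\[
-\int\log|f_{\omega_1}'(z\circ\sigma)|\,d\PP=\chi_0.
\]
Under $\PP_k$ the pair $(p,\ell)$ is a function of $(t,w_1\ldots w_t)$, so $H_{\PP_k}(\omega_1\mid p,\ell)\ge n_k^{-1}\log\#\mathcal W_k$. Conditional entropy is upper semicontinuous under weak convergence, as one sees by conditioning on finite partitions with $\PP$-null boundaries. Thus $H_\PP(\omega_1\mid p,\ell)\ge s\chi_0$.

The $\sigma$-algebras generated by $(p,\ell)\circ T^n$ increase to the Borel $\sigma$-algebra of $X$. Invariant sets are therefore measurable with respect to $(p,\ell)$ up to null sets, and $H_\PP(\omega_1\mid p,\ell)$ is the average of the same quantity over the ergodic components of $\PP$. Choose a component for which $H(\omega_1\mid p,\ell)\ge s\chi$, where $\chi$ is the exponent of its marginal $m$. Then $h\ge s\chi>0$, so $\dim m\ge s$. If $m$ were not flat, Proposition \ref{prop-marstrand} and Lemma \ref{lemma-count}\,(2) would give $s\le\max\{0,\delta-1\}$.
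\end{proof}

Consequently, if $K$ is covered by a regular system as in \eqref{eq-cover}, then
\begin{equation}\label{eq-main}
\dims K\le\max\Big\{0,\ \delta-1,\ \sup_{m\text{ flat}}\dim m\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-ifs}]
After passing to an iterate, $\Phi$ is a system in which $\cL$ consists of all words, and \eqref{eq-cover} holds with the identity as the only chart $\iota_i$. By separation and bounded distortion, the sets $f_w(K)$ with $w\in\cL(r)$ are at distance $\gtrsim r$ from each other. This gives (H1), and (H2) with $\delta=\dim K$. The assumption on straight arcs implies that $p\mapsto\varphi_p$ is injective. By Lemma \ref{lemma-flat} and \eqref{eq-distinct} it also excludes flat measures. Now apply \eqref{eq-main} and \eqref{eq-lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-klein}]
The limit set of $\Gamma_C$ lies in $\Lambda\cap C$. If $\Gamma_C$ is non-elementary, its limit set has dimension at least $\delta(\Gamma_C)$ by the theorem of Bishop and Jones \cite{BiJ}. In view of \eqref{eq-lower}, \eqref{eq-main} and Lemma \ref{lemma-coding}, it remains to verify (H3) for the system of Section \ref{sec-coding}, and to show that every flat measure $m$ satisfies $\dim m\le\delta(\Gamma_C)$ for some circle $C$.

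\emph{Poles.} We have $\varphi_w(x)=x/(1-\kappa_wx)$ and $\varphi_p(x)=x/(1-\kappa_px)$ with $|\kappa_w|,|\kappa_p|\le1$. By \eqref{eq-limit}, $\kappa_p-\kappa_w=O(r_w)$ if $w$ is a suffix of $p$. We claim that, uniformly in $r$ and $\kappa\in\C$,
\begin{equation}\label{eq-poles}
\#\{w\in\cL(r):|\kappa_w-\kappa|\le br\}=O_b(1).
\end{equation}
Indeed, with $\psi(x)=rx/(1-\kappa x)$ the maps
\[
f_w\circ\psi^{-1}(y)=x_w+\frac{f_w'(0)}r\cdot\frac y{1-y(\kappa_w-\kappa)/r}
\]
lie in a compact subset of $\mathrm{PSL}_2(\C)$ depending only on $b$. Hence so do the quotients $f_w\circ f_{w'}^{-1}$, and \eqref{eq-poles} follows from discreteness. Applying \eqref{eq-poles} to long suffixes proves (H3).

Let $m$ be flat. Write $\xi=1/\kappa_p$ for the pole of $\varphi_p$, and $[x,y]$ for chordal distance. The analogue of Lemma \ref{lemma-count}\,(3) holds for $\xi$: if $I(P_n;V_n)=o(n)$ and $\zeta_n$ is a function of $V_n$, then
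\begin{equation}\label{eq-poleavoid}
\PP([\xi,\zeta_n]\le2^{-cn})\to0\qquad\text{for every $c>0$}.
\end{equation}
To see this, let $t=\lfloor c'n\rfloor$, with $c'>0$ so small that $r_w\ge2^{-cn}$ for all words of length $t$. By \eqref{eq-poles}, the event in \eqref{eq-poleavoid} confines $P_t$ to a set of $O(n)$ words determined by $V_n$. Since $m(P_t)\le2^{-ht/2}$ with probability tending to one, \eqref{eq-poleavoid} follows from \eqref{eq-KL}.

\emph{The circle has an atom.} The curve $C(p)$ is now part of a circle $C$, which passes through both $z$ and $\xi$. It is a function of $p$, and by Lemma \ref{lemma-flat} it is also almost surely a function of $q$. Write $C_t,z_t,\xi_t$ for the values of $C,z,\xi$ at $\sigma^t\omega$. By \eqref{eq-affine} and \eqref{eq-equivariant}, $f_{Q_n}$ maps $(C_n,z_n,\xi_n)$ to $(C_0,z_0,\xi_0)$.

Suppose that the law of $C$ has no atoms. Let $U=\omega_{1-n}\ldots\omega_{2n}$ and $t\in\{0,n\}$. Split $U$ into the part $U^-$ with indices at most $t$ and the remaining part $U^+$. Then
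\[
H(U\mid C_t)\ge H(U^-\mid q\circ\sigma^t)+H(U^+\mid p\circ\sigma^t)=3nh,
\]
so $I(U;C_t)=o(n)$. Couple $\omega,\omega'$ over $U$. As $U$ takes finitely many values, $C_t\ne C_t'$ almost surely. By \eqref{eq-coupled},
\begin{equation}\label{eq-window}
I\big(U;(C_t,C_t')\big)=o(n).
\end{equation}

Represent points of the sphere by non-zero vectors $\mathbf v\in\C^2$. A circle $C'$ is the null set of a Hermitian form $\mathsf h$ of determinant $-1$, unique up to sign, and we put $e_{C'}(x)=|\mathsf h(\mathbf v)|/|\mathbf v|^2$ when $\mathbf v$ represents $x$. If $g$ is a M\"obius map with spherical derivative $g^\#$, then
\begin{equation}\label{eq-transform}
e_{gC'}(gx)=g^\#(x)\,e_{C'}(x),\qquad[gx,gy]^2=g^\#(x)g^\#(y)[x,y]^2.
\end{equation}
Since $z_t\in B$ and $\xi_t\notin\D$, we have $[z_t,\xi_t]\asymp1$. Hence $C_t=g(\R\cup\{\infty\})$ for some $g$ in a fixed compact subset of $\mathrm{SL}_2(\C)$. The form of $C_t'$ restricts to a non-zero real quadratic form on $g\R^2$. Factorising it over $\C$, we find a number $\eta>0$ and points $\zeta^1,\zeta^2$ of the sphere, all determined by $(C_t,C_t')$, such that
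\[
e_{C_t'}(x)\asymp\eta\,[x,\zeta^1][x,\zeta^2],\qquad x\in C_t.
\]
By \eqref{eq-window} we may apply Lemma \ref{lemma-count}\,(3) and \eqref{eq-poleavoid} to $\sigma^t\omega$. They show that the ratio $\Delta_t=e_{C_t'}(z_t)/e_{C_t'}(\xi_t)$ lies between $2^{-n/2}$ and $2^{n/2}$ with probability tending to one, both for $t=0$ and for $t=n$. On the other hand $f_{Q_n}$ also maps $C_n'$ to $C_0'$, so \eqref{eq-transform} gives
\[
\frac{\Delta_0}{\Delta_n}=\frac{f_{Q_n}^\#(z_n)}{f_{Q_n}^\#(\xi_n)}\asymp f_{Q_n}^\#(z_n)^2\lesssim4^{-n}.
\]
This is a contradiction.

\emph{The stabiliser.} There are therefore a circle $C_*$ and an index $i$ such that the event $E$, that $C=C_*$ and $\omega_1$ has initial index $i$, has positive measure. By ergodicity, $m(E\cap\sigma^{-n}E)\ge m(E)^2/2$ for infinitely many $n$. On $E\cap\sigma^{-n}E$ the map $\iota_i\circ f_{Q_n}\circ\iota_i^{-1}$ is an element of $\Gamma$ preserving $\iota_iC_*$, and different words $Q_n$ give different elements. Keeping only $\varepsilon$-typical words, we obtain for infinitely many $n$ at least $2^{(h-2\varepsilon)n}$ elements $g\in\Gamma_{\iota_iC_*}$ with
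\[
\|g\|^2\asymp r_{Q_n}^{-1}\le2^{(\chi+\varepsilon)n}.
\]
Since $\|g\|^2\asymp e^{\dist(o,go)}$ for a base point $o$ of hyperbolic space, $\delta(\Gamma_{\iota_iC_*})\ge h/\chi$.
\end{proof}

We turn to Theorem \ref{thm-julia}. Let $f(x)=x^2+c$ be hyperbolic with $c\ne0$, and let $\Omega$ be the closure in $\C$ of $\{f^n(0):n\ge1\}$. This countable set consists of the critical orbit and at most one attracting cycle, and it is disjoint from $J_c$. The critical point is not strictly preperiodic, since it would then lie in $J_c$ \cite[Section 14]{Mi}. So $f$ is injective on $\Omega$, that is,
\begin{equation}\label{eq-postcritical}
\Omega\cap(-\Omega)\subset\{0\}.
\end{equation}

We recall the global form of limit geometries; see \cite{LM}. Let $\mathbf y=(y_0,y_1,\dots)$ be a backward orbit in $J_c$, so that $f(y_{n+1})=y_n$. Put $\mathbf y^n=(y_n,y_{n+1},\dots)$ and $\lambda_n=(f^n)'(y_n)$, and let $g_n$ be the branch of $f^{-n}$ sending $y_0$ to $y_n$. As in \eqref{eq-limit}, the maps $\lambda_n(g_n-y_n)$ converge near $y_0$ to a univalent map $\psi_{\mathbf y}$. The branches $g_n$ continue along every path in $\C\setminus\Omega$, and by the theorems of Koebe and Vitali so does $\psi_{\mathbf y}$. The inverse $F_{\mathbf y}=\psi_{\mathbf y}^{-1}$ is univalent on a disc about $0$ which does not depend on $\mathbf y$, and
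\begin{equation}\label{eq-poincare}
F_{\mathbf y}(t)=f^n\big(F_{\mathbf y^n}(t/\lambda_n)\big).
\end{equation}
Thus $F_{\mathbf y}$ extends to an entire function whose critical values lie in $\Omega$. An arc through $y_0$ is \emph{straight for $\mathbf y$} if $\psi_{\mathbf y}$ maps it, near $y_0$, into a line.

\begin{lemma}\label{lemma-quadratic}
If an arc through $x\in J_c$ is straight for two different backward orbits of $x$, then $c$ is real and the arc is contained in $\R$ near $x$.
\end{lemma}

\begin{proof}
We first show that, for every $\mathbf y$,
\begin{equation}\label{eq-ramified}
\text{$c$ is the only point of $\C$ with no simple preimage under $F_{\mathbf y}$}.
\end{equation}
By \eqref{eq-poincare}, $F_{\mathbf y}-c$ is a square, so $c$ has no simple preimage. Each $F_{\mathbf y}$ is surjective: if it omitted $b$, then $F_{\mathbf y^2}$ would omit $f^{-2}(b)$, which has at least two points as $c\ne0$, contrary to Picard's theorem. If $b\ne c$, then by \eqref{eq-postcritical} one of the two points of $f^{-1}(b)$ lies outside $\Omega$. This point has a simple preimage under $F_{\mathbf y^1}$, which yields a simple preimage of $b$ under $F_{\mathbf y}$.

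Pull the given arc back to the first time at which the two orbits differ. We obtain backward orbits $\mathbf y,\mathbf y'$ with $y_0'=-y_0$, and an arc $\gamma$ through $y_0$ such that $\gamma$ is straight for $\mathbf y$ and $-\gamma$ is straight for $\mathbf y'$. It suffices to prove that $c\in\R$ and $\gamma\subset\R$. Choose unit complex numbers $e,e'$ such that both $F(t)=F_{\mathbf y}(et)$ and $G(t)=-F_{\mathbf y'}(e't)$ parametrise $\gamma$ for small real $t$. Near $y_0$ the Schwarz reflection $S$ in $\gamma$ is given by
\begin{equation}\label{eq-reflection}
S(x)=F\big(\overline{F^{-1}(x)}\big)=G\big(\overline{G^{-1}(x)}\big).
\end{equation}

Let $\Omega'=\Omega\cup(-\Omega)\cup\{0\}$. The germ $S$ continues along every path in $\C\setminus\Omega'$, and both formulas in \eqref{eq-reflection} persist. If $D$ is a disc which misses either $\Omega$ or $-\Omega$, then one of the two formulas extends any such germ based in $D$ to all of $D$. As $D\setminus\Omega'$ is connected, the germs of this extension on $D\setminus\Omega'$ are again continuations of $S$ within $\C\setminus\Omega'$. By \eqref{eq-postcritical} such discs cover $\C\setminus\{0\}$. Hence $S$ continues along every path in $\C\setminus\{0\}$.

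By \eqref{eq-ramified}, $F$ has a simple zero. Join $t=0$ to a point near this zero by a path avoiding the countable set $F^{-1}(\Omega')$. Continuing $S$ along the image of this path gives a branch which extends to a neighbourhood of $0$. The monodromy around $0$ is therefore trivial, and $S$ extends to an antiholomorphic map of $\C$. By the identity theorem,
\[
S\circ S=\mathrm{id},\qquad S(F(t))=F(\bar t),\qquad S(G(t))=G(\bar t).
\]
So $S$ is the reflection in a line containing $F(\R)$. By \eqref{eq-ramified}, the second identity forces $S(c)=c$ and the third forces $S(-c)=-c$. The line is therefore $c\R$.

Finally write $F=F_1^2+c$, where $F_1(t)=F_{\mathbf y^1}(et/\lambda_1)$. Then $F_1(t)^2\in c\R$ for real $t$. So $F_1$ maps a real interval into a line $\ell_1$ through $0$, all of whose points have their squares in $c\R$. The reflection $S_1$ in $\ell_1$ satisfies $S_1(F_1(t))=F_1(\bar t)$, so $c\in\ell_1$ by \eqref{eq-ramified}. Thus $c^2\in c\R$. This means that $c\in\R$, and $\gamma\subset c\R=\R$.
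\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-julia}]
We use the system of Section \ref{sec-coding}. An admissible past $p$ with final index $j$ determines a backward orbit $\mathbf y$ of each point of $J_c\cap\iota_j(\D)$, and $\psi_{\mathbf y}\circ\iota_j$ equals $\varphi_p$ followed by an affine map.

Suppose that $p,p'$ have the same final index $j$ and that $\varphi_p=\varphi_{p'}$. Then arcs in every direction through $b_j$ are straight for both backward orbits of $b_j$, so these orbits coincide by Lemma \ref{lemma-quadratic}. By the definition of $\cL$, suffixes of $p$ and $p'$ of the same length are then equal whenever their initial indices agree. Hence at most $M$ admissible pasts with final index $j$ share a limit geometry, and (H3) holds.

Now let $m$ be flat and couple $\omega,\omega'$ over $q$. Let $j$ be the initial index of $\omega_1$, and put $x=\iota_j(z)\in J_c$. By \eqref{eq-distinct}, the pasts $p$ and $p'$ almost surely determine different backward orbits of $x$. By Lemma \ref{lemma-flat}, the curve $\iota_jC(p)$ is straight for both. Lemma \ref{lemma-quadratic} shows that $c\in\R$ and that $x\in\R$ almost surely. So there are no flat measures if $c\notin\R$. If $c\in\R$, every flat measure has $\dim m\le\dim(J_c\cap\R)$ by Lemma \ref{lemma-count}\,(2). The theorem follows from \eqref{eq-main}, \eqref{eq-lower} and the trivial bound $\dims J_c\ge\dim(J_c\cap\R)$.
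\end{proof}

\end{document}
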